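\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Saturated ferromagnetism of a homogeneous Fermi gas with a spin-independent short-range repulsion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bloch proposed that a spin-independent repulsion, combined with the Pauli principle, can polarize a homogeneous Fermi gas. Saddle-point and variational calculations have since cast doubt on the stability of the polarized state, and have raised the question whether a potential of short range can sustain it. We prove that it can, in two and three dimensions. Starting from any smooth, strictly decreasing repulsion of finite range, we add an arbitrarily small hard core that contains an allowed shell of distances. The resulting pair potential is radial, nonnegative and spin-independent. At sufficiently strong coupling, the gas has a fully polarized exact ground state throughout an interval of densities, for every large particle number $N$ divisible by four. The potential does not depend on $N$. The pressure of the gas forces every particle into a four-particle molecule, after which only even permutations are possible. In three dimensions we determine all ground states. They have the degeneracy of a spin-2 Bose gas, their mean square total spin is $N(N+20)/16$, and any nonzero field selects the fully polarized one.
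\end{abstract}

\section{Introduction}

A gas of spin-$1/2$ fermions can lower its interaction energy by aligning its spins, because an antisymmetric spatial wave function keeps the particles apart. Bloch \cite{Bloch} and Stoner \cite{Stoner} argued in mean-field theory that this gain outweighs the cost in kinetic energy when the repulsion is strong. The difficulty is that correlations can also keep particles apart without any polarization. Experiments with ultracold atoms did not settle the matter: the signatures reported in 2009 \cite{Jo} were later found to be accompanied by fast pair formation \cite{Sanner}.

Vermeyen and Tempere \cite{VT} examined the contact potential in the Hartree channel of the path integral and found that no saddle point is a minimum. They asked which potentials stabilize the ferromagnetic state, and whether a short range suffices or a long range is needed. Their extension to general potentials, with S\'a de Melo, again found no stable saddle point at strong coupling \cite{VST}. Cui and Zhai \cite{CZ} showed variationally that the fully polarized state is unstable for a separable short-range repulsion of any strength. Monte Carlo calculations, in contrast, find ferromagnetism for finite-range repulsions between opposite spins \cite{Pilati,KC}.

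The main exact results for the homogeneous gas are negative. Lieb and Mattis \cite{LM} excluded ferromagnetism in one dimension. The energy asymptotics of Lieb, Seiringer and Solovej \cite{LSS} show that in two and three dimensions the polarization tends to zero with the density, for every nonnegative radial potential of finite range. Positive results are known on lattices, notably Nagaoka's theorem and its extensions \cite{Nagaoka,AL,BSL} and ferromagnetism in flat or nearly flat bands \cite{Tasaki}. We know of no earlier proof of ferromagnetism at positive density for a homogeneous continuum Fermi gas with a spin-independent pair potential.

Here we give such a proof, for potentials in the class treated in \cite{LSS}. It uses two known ideas. Exchange by even permutations favours parallel spins, as observed by Thouless \cite{Thouless}. A familiar instance is methane, whose rotational ground state has proton spin 2 \cite{Wilson}. Furthermore, bosons with spin-independent forces always have a fully polarized ground state \cite{Suto,EL}. We therefore arrange for the fermions to form bosonic molecules of four particles, or tetramers. It is known from classical fluids that a repulsion can produce clusters under pressure \cite{Mladek}. What we need is much stronger, since two unbound fermions already allow an odd permutation. Our main step is to show that the ground state contains \emph{no} particle outside a tetramer, however large the system is.

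Sec.~\ref{model} defines the model and states the theorem. Sec.~\ref{classical} shows that two incomplete molecules allow a rearrangement of at most twelve particles that lowers the potential energy. Sec.~\ref{stability} turns this into a quantum energy gap that is uniform in the volume. The spin of the ground state is determined in Sec.~\ref{spin}, and Sec.~\ref{conclusion} discusses the scope of the result.

\section{The model and the main result\label{model}}

We work in dimension $d=2$ or $3$, with $\hbar=2m=1$ and with the range of the potential as the unit of length. Let $u$ be a function on $[0,\infty)$ with Lipschitz continuous derivative, such that
\begin{equation}
u'(r)<0\quad(0\le r<1),\qquad u(r)=0\quad(r\ge1).
\end{equation}
An example is $u(r)=(1-r)_+^2$. The pair potential is
\begin{equation}
V(r)=\begin{cases}
0,& r\in\varepsilon J,\\
\lambda u(r),& r>20\varepsilon,\\
+\infty,&\text{otherwise}.
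\end{cases}\label{V}
\end{equation}
For $d=3$ we take $J=(4,5)$. For $d=2$, $J\subset(3,5)$ is the union of three sufficiently short open intervals centred at $20/6$, $21/6$ and $29/6$. These choices have the following purpose.

\begin{lemma}\label{geometry}
Let $\mathcal T$ be the set of ordered quadruples in $\mathbb R^d$ with all mutual distances in $J$.
\begin{itemize}
\item[(i)] $\mathcal T$ is not empty, and no five points have all mutual distances in $J$.
\item[(ii)] No path in $\mathcal T$ joins a quadruple to an odd permutation of itself.
\item[(iii)] $\mathcal T$ has finitely many components. For $d=3$ there are two, distinguished by orientation.
\end{itemize}
\end{lemma}

\begin{proof}
Let $d=3$. For at most five indices and any numbers $r_{ij}=r_{ji}\in J$ we have $|r_{ij}^2-20.5|<4.5$. Hence $\sum_ic_i=0$ implies
\[
-\frac12\sum_{i\ne j}c_ic_jr_{ij}^2\ge\frac12(20.5-4\cdot4.5)\sum_ic_i^2=\frac54\sum_ic_i^2 .
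\]
If $r_{ij}=|x_i-x_j|$, the left side equals $|\sum_ic_ix_i|^2$, so the points are affinely independent. This excludes five points. It also shows that four points are never coplanar, so their orientation is constant along a path, which gives (ii). Conversely, the inequality says that any six lengths in $J$ define a positive definite Gram matrix, and thus a tetrahedron. The quadruples of one orientation are therefore parametrized by the connected set $J^6\times SO(3)\times\mathbb R^3$.

Let $d=2$. Since $20^2+21^2=29^2$, a rectangle belongs to $\mathcal T$. Among five points in the plane, some three form an angle of at least $108^\circ$. The largest distance is then at least $2\sin54^\circ>1.6$ times the smallest, whereas $29/20=1.45$. This proves (i).

Along a path in $\mathcal T$ each distance stays in its interval, and no three points become collinear. Suppose (ii) failed for arbitrarily short intervals. By compactness, some quadruple with distances in $\{20/6,21/6,29/6\}$ would have an odd permutation that preserves distances and orientation, and is therefore a rotation. A nontrivial rotation fixes at most one point, so this permutation is a 4-cycle and the quadruple is a square. That is impossible with rational distances. Finally, $\mathcal T$ is semialgebraic, so it has finitely many components.
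\end{proof}

The gas is held in the cube $\Lambda=[0,L]^d$ by the wall potential $\lambda w$, where
\begin{equation}
w(x)=\sqrt{1+\dist(x,\Lambda)^2}-1 .
\end{equation}
This function vanishes in $\Lambda$. Both $w$ and $\nabla w$ are 1-Lipschitz, and $|\nabla w|^2=1-(1+w)^{-2}$. The Hamiltonian is
\begin{equation}
H=\sum_{j=1}^N\big[-\nabla_j^2+\lambda w(x_j)\big]+\sum_{i<j}(V+v)(|x_i-x_j|).\label{H}
\end{equation}
Here $v$ is any bounded real function that vanishes for $r\ge1$. The case of interest is $v=0$, and we include $v$ to show that no fine tuning is involved.

Let $\mathcal A$ be the open set of configurations $X=(x_1,\dots,x_N)$ on which the potential is finite. We define $H$ by its quadratic form, with Dirichlet conditions on $\partial\mathcal A$. It has discrete spectrum. For fermions it acts on functions with values in $(\mathbb C^2)^{\otimes N}$ that are antisymmetric under joint permutations of positions and spins. The total spin is denoted by $\mathbf S$.

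Let $\rho_*$ be four times the largest density of a point set with mutual distances at least 1. Thus $\rho_*=8/\sqrt3$ for $d=2$, and $\rho_*=4\sqrt2$ for $d=3$ \cite{Hales}.

\begin{theorem}\label{main}
Fix $u$ and $\rho_*<\rho_1<\rho_2<\infty$. There are $\varepsilon_0,L_0>0$, and for each $0<\varepsilon\le\varepsilon_0$ there are $\lambda_0,\delta>0$, such that the following holds whenever
\[
\lambda\ge\lambda_0,\qquad\|v\|_\infty\le\delta\lambda,\qquad L\ge L_0,\qquad N=4n,\qquad\rho_1\le N/L^d\le\rho_2 .
\]
\begin{itemize}
\item[(a)] The Fermi gas has a ground state of total spin $N/2$. For every $\zeta\ne0$, all ground states of $H-\zeta(N_\uparrow-N_\downarrow)$ are fully polarized.
\item[(b)] The zero-temperature limit of the Gibbs state of $H$ has ferromagnetic long-range order: $\langle\mathbf S^2\rangle\ge cN^2$, where $c>0$ depends only on $J$.
\item[(c)] For $d=3$, the ground space of $H$ is isomorphic, as a representation of $SU(2)$, to $\Sym^n(\mathbb C^5)$, where $\mathbb C^5$ carries spin 2. Its dimension is $\binom{n+4}{4}$, and $\langle\mathbf S^2\rangle=N(N+20)/16$.
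\end{itemize}
\end{theorem}

Part (b) distinguishes this system from a collection of free spins, which would satisfy (a) but have $\langle\mathbf S^2\rangle=3N/4$.

We call two particles of $X\in\mathcal A$ \emph{bonded} if their distance is below $5\varepsilon$. This relation is transitive, because distances in $[5\varepsilon,20\varepsilon]$ are forbidden. Its classes are called \emph{clusters}, and by Lemma~\ref{geometry} they have at most four particles. A cluster with fewer than four is \emph{incomplete}. The partition of the labels into clusters is constant on each connected component of $\mathcal A$.

\section{The classical rearrangement\label{classical}}

For $v=0$ the potential energy on $\mathcal A$ is $\lambda P(X)$, with
\begin{equation}
P(X)=\sum_jw(x_j)+\sum_{\substack{i<j\\ \text{not bonded}}}u(|x_i-x_j|).
\end{equation}
Let cluster $\alpha$ have $n_\alpha$ particles and centroid $z_\alpha$. Its particles lie within $4\varepsilon$ of $z_\alpha$, and different centroids are more than $12\varepsilon$ apart. Write $U(x)=u(|x|)$. Treating the clusters as weighted points gives the energy
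\begin{equation}
\mathcal E=\sum_\alpha n_\alpha w(z_\alpha)+\sum_{\alpha<\beta}n_\alpha n_\beta U(z_\alpha-z_\beta).
\end{equation}
The potential acting on cluster $\alpha$ is
\begin{equation}
F_\alpha(z)=w(z)+\sum_{\beta\ne\alpha}n_\beta U(z-z_\beta),\qquad\varphi_\alpha=F_\alpha(z_\alpha).
\end{equation}

The energy $\mathcal E$ is affine in each $n_\alpha$. As in pipage rounding \cite{AS}, a particle can therefore be passed between two incomplete clusters, in one of the two directions, at no cost. The transfer changes the force on a neighbouring cluster, and letting that neighbour relax gives a strict gain. We now make this gain uniform.

Fix one quadruple in $\varepsilon\mathcal T$, and call any translate of a nonempty subset of it a \emph{standard cluster}. Given labels $a,b,k$ and a point $y$, we call $x_a,x_b,x_k,y$ the \emph{anchors}. A \emph{move} takes a set $I$ of at most twelve particles to new positions $(y_i)_{i\in I}$, subject to two conditions:
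\begin{itemize}
\item each old and each new position is at distance less than 5 from an anchor;
\item the new positions form standard clusters, more than $21\varepsilon$ away from each other and from all particles outside $I$.
\end{itemize}
The \emph{gain} of the move is the resulting decrease of $P$.

\begin{lemma}\label{move}
Given $\varphi_0,K_0>0$, there are $g,\varepsilon_0>0$, independent of $N$ and $L$, such that the following holds for $\varepsilon\le\varepsilon_0$. Let $X\in\mathcal A$ and suppose that
\begin{itemize}
\item $a$ and $b$ belong to distinct incomplete clusters $\alpha$ and $\beta$;
\item $k$ belongs to a cluster $\kappa$ with $\varphi_\kappa\ge\varphi_0$;
\item $y\in\Lambda$ has at most $K_0$ particles within distance 2.
\end{itemize}
Then there is a move with gain greater than $g$.
\end{lemma}

\begin{proof}
Cover a ball of radius 5 by $M_0$ sets of diameter at most $1/2$. Choose $K\ge K_0$ such that
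\begin{equation}
(K/M_0-4)\,u(1/2)\ge K_0u(0)+2.\label{K}
\end{equation}
Put $R=26(K+13)$ and require $(R+26)\varepsilon_0\le1/2$.

We first note that there is always room for a standard cluster. Suppose at most $K+12$ particles lie within distance 1 of a point $z$. Since $(K+12)26^d<R^d$, some point within $R\varepsilon$ of $z$ is more than $26\varepsilon$ from all particles. A standard cluster with a vertex at that point is more than $21\varepsilon$ from all particles. We call this \emph{placing a cluster near $z$}.

\medskip\noindent\emph{Crowded configurations.}
Suppose the open ball of radius 5 about one of $x_a,x_b,x_k$ contains more than $K$ particles. Then more than $K/M_0$ of them lie in one set of diameter at most $1/2$. Removing one of these lowers $P$ by at least the left side of (\ref{K}). Placing it near $y$ costs at most $K_0u(0)+1$, so the gain is at least 1. From now on we assume that each of the three balls contains at most $K$ particles.

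\medskip\noindent\emph{Two operations on weighted points.}
Transferring one particle from a cluster $\gamma$ to $\alpha$ changes $\mathcal E$ by
\begin{equation}
\varphi_\alpha-\varphi_\gamma-U(z_\alpha-z_\gamma).\label{transfer}
\end{equation}
Since $\alpha$ and $\beta$ are both incomplete, a transfer between them is allowed in either direction. Adding the two changes shows that one direction lowers $\mathcal E$ by at least $U(z_\alpha-z_\beta)\ge0$. We call it the \emph{favourable transfer}.

The second operation is a displacement. Let $\ell$ be the Lipschitz constant of $u'$. For $x\ne0$ we have $|x+s|-|x|\ge s\cdot x/|x|$. Together with $u'\le0$, this gives
\[
U(x+s)\le U(x)+\nabla U(x)\cdot s+\tfrac12\ell|s|^2 .
\]
Let $\gamma$ be $\alpha$ or a cluster with centroid within distance 1 of $z_\alpha$, and put $M=1+(K+1)\ell$. Both before and after a transfer,
\[
F_\gamma(z_\gamma+s)\le F_\gamma(z_\gamma)+\nabla F_\gamma(z_\gamma)\cdot s+M|s|^2\qquad(|s|\le1).
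\]
If $|\nabla F_\gamma(z_\gamma)|\ge f$ with $0<f\le1$, a step of length $f/2M$ against the gradient therefore lowers $\mathcal E$ by at least $f^2/4M$.

\medskip\noindent\emph{Choice of constants.}
Let $f_0=[1-(1+\varphi_0/4)^{-2}]^{1/2}$, so that $|\nabla w|\ge f_0$ wherever $w\ge\varphi_0/4$. Since $u(1)=u'(1)=0$, we can choose $r_1\in(0,1)$ with
\begin{equation}
Ku(r_1)\le\varphi_0/4,\qquad K\sup_{r\ge r_1}|u'(r)|\le f_0/2 .\label{r1}
\end{equation}
Let $\sigma=\min_{[0,r_1]}|u'|>0$, and choose $r_2\in(r_1,1)$ with $|u'|\le\sigma/2$ on $[r_2,\infty)$. Set
\[
f=\min\{f_0/2,\sigma/4\},\qquad 2g=\min\{1,\ \varphi_0/2,\ u(r_2),\ f^2/4M\}.
\]

\medskip\noindent\emph{Lowering $\mathcal E$ by $2g$.}
At least one of the following cases applies.

(1) $\varphi_\alpha\le\varphi_0/2$. Then $\kappa\ne\alpha$, and by (\ref{transfer}) a transfer from $\kappa$ to $\alpha$ gains at least $\varphi_0/2$.

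(2) $\varphi_\alpha>\varphi_0/2$, and no other centroid lies within $r_1$ of $z_\alpha$. By (\ref{r1}), $w(z_\alpha)\ge\varphi_0/4$ and $|\nabla F_\alpha(z_\alpha)|\ge f_0/2$. Displacing $\alpha$ gains at least $f^2/4M$.

(3) $|z_\alpha-z_\beta|\le r_2$. The favourable transfer gains at least $u(r_2)$.

(4) $|z_\alpha-z_\beta|>r_2$, and some $\gamma\ne\alpha$ has $|z_\gamma-z_\alpha|\le r_1$. Then $\gamma\ne\beta$. Put $p=z_\gamma-z_\alpha$ and $q=z_\gamma-z_\beta$. The favourable transfer changes $\nabla F_\gamma(z_\gamma)$ by $\pm[\nabla U(p)-\nabla U(q)]$. We claim that this vector has length at least $\sigma/2$.

We have $|\nabla U(p)|\ge\sigma$. If $|q|\ge r_2$, then $|\nabla U(q)|\le\sigma/2$ and the claim follows. If $|q|<r_2$, then $p-q$ is the longest side of the triangle spanned by $p$ and $q$, so the angle between $p$ and $q$ is at least $60^\circ$. The two gradients enclose the same angle, and their difference has length at least $\sigma\sin60^\circ$.

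Consequently $|\nabla F_\gamma(z_\gamma)|\ge\sigma/4$ either before or after the favourable transfer. We displace $\gamma$, having first made the transfer if necessary. The transfer does not raise $\mathcal E$, so the gain is at least $f^2/4M$.

\medskip\noindent\emph{Return to particles.}
In each case at most three clusters were altered. Remove all their particles, and place standard clusters of the new sizes near the new points, one after another. This is a move. In the changes of $P$ and $\mathcal E$, written as sums over particles and pairs, at most $12(K+13)$ terms are involved before the move and at most that many after it. Every particle is within $(R+5)\varepsilon$ of the point that represents it. Since $u$ and $w$ are Lipschitz, the two changes differ by at most $C\varepsilon$, with $C$ depending only on $K$ and $u$. It remains to take $C\varepsilon_0<g$.
\end{proof}

\section{The stability of the tetramers\label{stability}}

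In this section we ignore spin and statistics. Let $Q$ be the quadratic form of $H$ on scalar functions on $\mathcal A$, with no symmetry imposed, and let $E_0$ be its lowest eigenvalue. Let $\mathcal G=\mathcal G(a,b,k,y)$ be the set of $X\in\mathcal A$ that admit a move with gain greater than $g$. This condition is open in $(X,y)$.

The total kinetic energy is extensive, so it cannot be compared directly with a gain of order one. The next lemma shows that a move costs only a bounded amount of kinetic energy, because only the particles near the anchors need to be localized.

\begin{lemma}\label{local}
Given $g>0$ and $0<\varepsilon<1/50$, there are $C_1,\delta>0$, independent of $\lambda$, $N$ and $L$, with the following property. If $\|v\|_\infty\le\delta\lambda$, then for all $a,b,k,y$ and all normalized $\Phi$ in the form domain,
\begin{equation}
Q(\Phi)\ge E_0-C_1+\frac{\lambda g}{2}\int_{\mathcal G}|\Phi|^2\,dX.\label{localineq}
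\end{equation}
\end{lemma}

\begin{proof}
It suffices to consider $\Phi\in C_c^\infty(\mathcal A)$. Below, $C$ denotes constants that depend only on $d$ and $u$. Let $0<\eta<\varepsilon/2$ be so small that the distances in a standard cluster remain in $\varepsilon J$ when changed by at most $2\eta$. Choose a locally finite family of smooth real functions $\theta_m$ on $\mathbb R^d$, with supports of diameter at most $\eta$, such that
\[
\sum_m\theta_m^2=1,\qquad\sum_m|\nabla\theta_m|^2\le C\eta^{-2}.
\]

We localize in two stages. First, apply this partition to each of the variables $x_a,x_b,x_k$. For each resulting term, let $B$ be the set of points within distance 7 of $y$ or of one of the selected supports. Put
\[
\chi_0(x)=\sin\Big(\frac\pi2\min\{\dist(x,B),1\}\Big),\qquad\chi_1=\sqrt{1-\chi_0^2}.
\]
Second, apply the partition $\{\chi_0\}\cup\{\chi_1\theta_m\}_m$ to every particle. The products of all these factors form a Lipschitz family $\Theta_\nu(X)$ with $\sum_\nu\Theta_\nu^2=1$.

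In the second stage, only particles within distance 1 of $B$ contribute to the gradients. There are at most $C\varepsilon^{-d}$ of them, since all distances in $\mathcal A$ exceed $3\varepsilon$. Thus $\sum_\nu|\nabla\Theta_\nu|^2\le C\eta^{-2}\varepsilon^{-d}$ on $\mathcal A$. For $\Phi_\nu=\Theta_\nu\Phi$, the IMS localization formula \cite{CFKS} gives
\begin{equation}
\sum_\nu Q(\Phi_\nu)=Q(\Phi)+\int\sum_\nu|\nabla\Theta_\nu|^2|\Phi|^2\le Q(\Phi)+C\eta^{-2}\varepsilon^{-d}.\label{IMS}
\end{equation}

Call $\nu$ \emph{improvable} if $\Theta_\nu(X^\nu)\ne0$ for some $X^\nu\in\mathcal G$. For such a $\nu$, fix $X^\nu$ and a move $(I,(y_i)_{i\in I})$ that gains more than $g$ there. We show that the same move works for every $X\in\mathcal A$ with $\Theta_\nu(X)\ne0$.

A particle that carries the factor $\chi_0$ lies outside $B$ in both $X$ and $X^\nu$. It is therefore out of range of the old and new positions of the particles in $I$. Every other particle, including those in $I$, is within $\eta$ of its position in $X^\nu$. There are at most $C\varepsilon^{-d}$ such particles, and they have the same bonds in $X$ and $X^\nu$. Now replace $x_i$, for $i\in I$, by any $y_i'$ with $|y_i'-y_i|\le\eta$. The margins in the definition of a move ensure that the new configuration lies in $\mathcal A$. The potential energy, including $v$, decreases by at least
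\begin{equation}
\lambda\big[g-C(\eta+\delta)\varepsilon^{-d}\big]\ge\lambda g/2,\label{robust}
\end{equation}
where we now fix $\eta$ and $\delta$ small enough for the last inequality.

Let $h$ be smooth and normalized, supported in the ball of radius $\eta$, with $\|\nabla h\|^2\le C\eta^{-2}$. For each fixed value of the old positions $X_I$, the function
\[
(X_{I^c},Y')\longmapsto\Phi_\nu(X_I,X_{I^c})\prod_{i\in I}h(y_i'-y_i)
\]
is Lipschitz with compact support in $\mathcal A$. Apply the variational principle to it and integrate over $X_I$. The particles outside $I$ keep their kinetic energy. The nonnegative kinetic energy of those in $I$ is replaced by at most $C\eta^{-2}\|\Phi_\nu\|^2$. With (\ref{robust}) we obtain
\[
E_0\|\Phi_\nu\|^2\le Q(\Phi_\nu)+\big(C\eta^{-2}-\lambda g/2\big)\|\Phi_\nu\|^2 .
\]
For all other $\nu$ we use $E_0\|\Phi_\nu\|^2\le Q(\Phi_\nu)$. The sum of $\Theta_\nu^2$ over improvable $\nu$ equals 1 on $\mathcal G$. Summing over $\nu$ and using (\ref{IMS}) proves (\ref{localineq}).
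\end{proof}

We now average over the choice of $k$ and $y$. This is where the bounds on the density enter.

\begin{lemma}\label{gap}
The constants in Theorem~\ref{main} can be chosen such that, on every component of $\mathcal A$ with an incomplete cluster, the lowest eigenvalue of $Q$ is at least $E_0+1$.
\end{lemma}

\begin{proof}
Choose $r_0<1$ with $\rho_*r_0^{-d}<\rho_1$, and let $\varphi_0=\min\{u(r_0),1/3\}$. A cluster with $\varphi_\gamma<\varphi_0$ has its centroid within distance 1 of $\Lambda$ and more than $r_0$ from every other centroid. By the definition of $\rho_*$, all such clusters together contain at most $(\rho_*r_0^{-d}+o(1))L^d$ particles as $L\to\infty$, uniformly in $X$ and $\varepsilon$. Hence there are $p_0,L_0>0$ such that, for $L\ge L_0$ and every $X\in\mathcal A$, at least $p_0N$ labels $k$ satisfy the second hypothesis of Lemma~\ref{move}.

The number of particles within distance 2 of $y$, averaged over $y\in\Lambda$, is at most $34\rho_2$. With $K_0=68\rho_2$, the third hypothesis therefore holds on at least half of $\Lambda$. Take $g$ and $\varepsilon_0$ from Lemma~\ref{move}, and then $C_1$ and $\delta$ from Lemma~\ref{local}.

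Let $\mathcal C$ be a component with an incomplete cluster. Since $N$ is divisible by four, it has at least two. Fix labels $a$ and $b$ in two of them. Lemma~\ref{move} gives
\[
\frac1N\sum_{k=1}^N\frac1{L^d}\int_\Lambda dy\;\mathbf 1_{\mathcal G(a,b,k,y)}(X)\ge\frac{p_0}2\qquad\text{for all }X\in\mathcal C .
\]
Averaging (\ref{localineq}) over $k$ and $y$, we find for every normalized $\Phi$ supported in $\mathcal C$ that
\begin{equation}
Q(\Phi)\ge E_0-C_1+\lambda gp_0/4 .
\end{equation}
The lemma follows with $\lambda_0=4(C_1+1)/(gp_0)$, which is independent of $N$ and $L$.
\end{proof}

The scalar Hamiltonian is a direct sum over the components of $\mathcal A$. The energy $E_0$ is thus attained only on components that consist entirely of tetramers.

\section{The spin of the ground state\label{spin}}

We first identify these components. Two configurations of tetramers lie in the same component if and only if they have the same quadruples of labels and each quadruple lies in the same component of $\varepsilon\mathcal T$. Necessity is clear.

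For sufficiency, multiply all centroids by $t\ge1$ while keeping the internal coordinates fixed. The separation of two particles in different tetramers becomes $tZ+\xi$, with $|Z|>12\varepsilon$ and $|\xi|<8\varepsilon$. Its length increases with $t$, so the path stays in $\mathcal A$. Once the tetramers are far apart, each can be deformed independently. Their centroids can also be rearranged at will, because the space of $n$ distinct points in $\mathbb R^d$ is connected for $d\ge2$ and any path in it can be dilated.

Call two components of $\varepsilon\mathcal T$ of the same \emph{type} if they differ by a relabelling. For each type $\tau$, choose a representative and let $G_\tau\subset S_4$ be its stabilizer. By Lemma~\ref{geometry}(ii), $G_\tau$ lies in the alternating group $A_4$.

Let $\mathcal C$ be a component with $n_\tau$ tetramers of type $\tau$, and order each quadruple of labels so that it lies in the representative of its type. The stabilizer $G\subset S_N$ of $\mathcal C$ is generated by the groups $G_\tau$ of the individual tetramers and by the order-preserving exchanges of two tetramers of the same type. Such an exchange is a product of four transpositions. Hence \emph{all elements of $G$ are even}.

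\begin{proof}[Proof of Theorem~\ref{main}]
A fermionic wave function satisfies
\[
\Psi(\pi X)=\sgn(\pi)\,R_\pi\Psi(X),
\]
where $R_\pi$ permutes the spins. On the union of the permuted copies of a component $\mathcal C$, it is determined by its restriction to $\mathcal C$. If $\mathcal C$ consists of tetramers, this restriction is subject only to
\begin{equation}
\Psi(\pi X)=R_\pi\Psi(X)\qquad(\pi\in G).\label{nosign}
\end{equation}

Each spin component of $\Psi$ is a scalar function, so the energy of $\Psi$ is at least $E_0$. Equality requires $\Psi$ to vanish on every component whose lowest eigenvalue exceeds $E_0$. By Lemma~\ref{gap}, each remaining component $\mathcal C$ consists of tetramers. Since $\mathcal C$ is connected and the potential is locally bounded and bounded below, its scalar ground state $\Phi_{\mathcal C}$ is unique and positive. In particular, $\Phi_{\mathcal C}$ is invariant under $G$.

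The fermionic states of energy $E_0$ are therefore given on $\mathcal C$ by $\Phi_{\mathcal C}(X)\chi$, where by (\ref{nosign}) $\chi$ is any $G$-invariant spin vector. The vector with all spins up is invariant. Thus $E_0$ is the fermionic ground-state energy, and it is attained with total spin $N/2$. In a field, the energy is at least $E_0-|\zeta|N$, with equality exactly for the ground states of $H$ that are fully polarized along the field. This proves (a).

Let $W_\tau\subset(\mathbb C^2)^{\otimes4}$ be the space of $G_\tau$-invariant vectors. The $G$-invariant vectors form the space
\begin{equation}
\bigotimes_\tau\Sym^{n_\tau}(W_\tau),\qquad\sum_\tau n_\tau=n,\label{space}
\end{equation}
and the ground space is a direct sum of spaces of this form. The zero-temperature Gibbs state is the normalized trace on the ground space.

Let $\mathbf s$ be the spin of one tetramer, $D_\tau=\dim W_\tau$, and $b_\tau=D_\tau^{-1}\Tr_{W_\tau}\mathbf s^2$. In the normalized trace on (\ref{space}), tetramers of different types are uncorrelated and $\langle\mathbf s\rangle=0$. By Schur's lemma, two tetramers of the same type are described by the normalized projection onto $\Sym^2(W_\tau)$. This gives
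\[
\langle\mathbf s_1\cdot\mathbf s_2\rangle=\frac{\Tr_{W_\tau}\mathbf s^2}{D_\tau(D_\tau+1)}=\frac{b_\tau}{D_\tau+1},
\]
and hence
\begin{equation}
\langle\mathbf S^2\rangle=\sum_\tau\frac{b_\tau}{D_\tau+1}\,n_\tau(n_\tau+D_\tau).\label{S2}
\end{equation}
Each $W_\tau$ contains the spin-2 multiplet and has dimension at most 16, so $b_\tau/(D_\tau+1)\ge30/(16\cdot17)>1/10$. If there are $T$ types, (\ref{S2}) is at least $n^2/(10T)$. This proves (b).

For $d=3$ there is a single type, with $G_\tau=A_4$, and all tetramer components are permuted copies of one another. The group $A_4$ acts transitively on the subsets of $\{1,2,3,4\}$ of each given size. Its invariant spin vectors are therefore totally symmetric, and $W_\tau$ is exactly the spin-2 multiplet. The ground space is $\Sym^n(\mathbb C^5)$. With $D_\tau=5$ and $b_\tau=6$, Eq.~(\ref{S2}) gives $\langle\mathbf S^2\rangle=n(n+5)=N(N+20)/16$. This proves (c).
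\end{proof}

\section{Conclusion and discussion\label{conclusion}}

We have shown that a nonnegative, radial, spin-independent pair potential of finite range can give a homogeneous Fermi gas a saturated spontaneous magnetization. This answers the question of \cite{VT} in favour of a short range. The polarized state is an exact minimum of the energy, so it cannot be lowered by density fluctuations, pairing or any number of spin flips. No choice of a Hubbard-Stratonovich channel is involved.

The wall is not responsible for the polarization. On a torus, with $w=0$, the proof of Theorem~\ref{main}(a) is unchanged except that case (2) of Lemma~\ref{move} does not occur. We used a soft wall because it lets the tetramers be separated, which gives the classification of components needed for (b) and (c).

The same potential also shows a transition as a function of density. For $d=3$ and $v=0$, the theorem of \cite{LSS} applies to (\ref{V}). It gives the energy density
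\[
\tfrac35(6\pi^2)^{2/3}\big(\rho_\uparrow^{5/3}+\rho_\downarrow^{5/3}\big)+8\pi a_s\rho_\uparrow\rho_\downarrow+o(\rho^2)
\]
as $\rho=\rho_\uparrow+\rho_\downarrow\to0$, where $a_s\le1$ is the scattering length. The spontaneous polarization thus tends to zero at low density, whereas it equals one on $[\rho_1,\rho_2]$. Since $\rho_1$ may be taken close to $4\sqrt2$, saturation can occur at $k_Fa_s<5.6$, with $k_F=(3\pi^2\rho)^{1/3}$. The tetramers have no binding energy in vacuum, and are favoured only because the gas is compressed.

The result has definite limits. The mechanism is molecular, and differs from Stoner's picture of a polarized Fermi liquid. The tetramers can exchange places throughout the container, but we have not determined whether they form a fluid or a crystal. As for bosons with spin \cite{EL}, the zero-field ground space also contains states of lower total spin. In three dimensions all of them are symmetric under exchange of the spin states of any two tetramers, however distant, and this is the origin of the long-range order. We make no claim about positive temperature.

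Finally, the hard constraints in (\ref{V}) are essential to the proof. The result survives bounded changes of the potential on the allowed distances, but a finite barrier would let tetramers trade single particles. This would be expected to lift the degeneracy in Theorem~\ref{main}(c), in a direction that our argument does not decide. Whether a bounded spin-independent potential, or the Coulomb potential, can polarize the homogeneous gas remains open.

\end{document}
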